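# Cell-like maps can raise the dimension of 4-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cell-like maps cannot raise the dimension of manifolds of dimension at most three, and they can raise the dimension of manifolds of dimension at least five. We settle the remaining case: every 4-manifold has an infinite-dimensional cell-like image. More precisely, every compactum of cohomological dimension at most one over all fields is a cell-like image of a compact subset of $\mathbb R^4$.

## 1. Introduction

A *compactum* is a compact metrizable space. A nonempty compactum is *cell-like* if every map from it to an ANR is null-homotopic. A proper surjection is *cell-like* if all its fibers are cell-like. We write $\dim$ for covering dimension and $\dim_G$ for cohomological dimension over $G$.

The cell-like mapping problem asks whether a cell-like map defined on an $n$-manifold can raise dimension. If it does, the image is necessarily infinite-dimensional. Much of extension theory grew out of this problem. The best previous results are as follows.

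* For $n\le3$ the answer is no. This is classical for $n\le 2$ and is due to Kozlowski and Walsh [KW] for $n=3$.
* Edwards and Walsh [W] proved that a compactum $X$ has $\dim_{\mathbb Z}X\le m$ if and only if it is a cell-like image of a compactum of dimension at most $m$.
* Dranishnikov [D1] constructed an infinite-dimensional compactum with $\dim_{\mathbb Z}=3$, so the answer is yes for $n\ge7$. He obtained $n=6$ in [D2].
* Dydak and Walsh [DW] constructed a compactum $X$ with
$$\dim X=\infty,\qquad \dim_{\mathbb Z}X=2,\qquad \dim_{\mathbb Z}(X\times X)=3 \tag{DW}$$
(see also [L, §1]). Since 2-dimensional compacta embed in $\mathbb R^5$, the answer is yes for $n\geq5$.

For $n=4$, Mitchell, Repovš and Ščepin [MRS] gave a general position criterion for the image to be finite-dimensional. To my knowledge the problem itself has remained open in this dimension. We solve it.

**Theorem A.** *Every nonempty topological 4-manifold admits a cell-like map onto an infinite-dimensional metrizable space. The nondegenerate fibers can be taken to lie in a compactum of dimension at most two inside any prescribed coordinate ball.*

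Thus a closed $n$-manifold admits a dimension-raising cell-like map if and only if $n\ge4$. Theorem A follows from (DW) and a general resolution theorem.

**Theorem B.** *Let $X$ be a nonempty compactum such that*
$$\dim_{\mathbb F}X\le1\quad\text{for }\mathbb F=\mathbb Q\text{ and for }\mathbb F=\mathbb Z/p,\ p\text{ any prime}. \tag{$*$}$$
*For every map $s:X\to\mathbb R^4$ and every $\varepsilon>0$ there are a compactum $C\subset\mathbb R^4$ with $\dim C\le2$ and a cell-like map $q:C\to X$ such that $|sq(y)-y|<\varepsilon$ for all $y\in C$.*

**Corollary C.** *For every $m\ge3$, some cell-like image of the 4-ball admits an essential map to $S^m$.*

Karasev and Valov [KV, Theorem 3.12], extending a theorem of Ancel, show that for quasi-finite $L$ the image of a closed map with $UV(L)$-connected fibers is an $ANE(L)$ with respect to $C$-spaces. The images in Corollary C are not ANRs, because cell-like maps between compact ANRs are homotopy equivalences. So the restriction to $C$-spaces cannot be dropped even when $L$ is a point and the domain is the 4-ball.

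### The method

Let $f:Y\to X$ be cell-like with $\dim Y\le2$. One would like to embed $Y$ in $\mathbb R^4$. This is possible when $\dim(Y\times Y)\le3$ [DRS, S]. But then $\dim_{\mathbb Q}Y\le1$, and cell-like maps on such $Y$ do not raise dimension [DD].

We do not embed $Y$. We approximate it by a 2-complex in $\mathbb R^4$ with double points. At each double point we replace the two discs by two disjoint complexes: a mapping telescope and a Moore complex. The space $Y$ need not map to the modified complex with the necessary control. It does so once we impose commutator relations that make the new part of the fundamental group nilpotent, because the obstructions can then be computed on $X$, where they vanish. The relations we need are realized by finger moves that keep the two sheets disjoint. The fingers create new loops, but these are null-homotopic at the previous scale. Iterating gives a decreasing sequence of open sets with intersection $C$.

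Finger moves are due to Casson [C]. The relations are modeled on Milnor's link groups [M]. Separating two discs by means of torsion, as in Lemma 6, is an idea from the theory of unstable intersections [MR, DRS, S].

Cohomology is Čech or sheaf cohomology; see [B] for its standard properties. Inequalities between maps are pointwise.

## 2. Obstruction theory on a cell-like resolution

In Sections 2–5, $X$ is a fixed nonempty compactum satisfying $(*)$.

Call an abelian group $A$ *admissible* if $A\otimes\mathbb Q/\mathbb Z=0$, that is, if $A\to A\otimes\mathbb Q$ is onto. Torsion groups and $\mathbb Q$ are admissible. Admissibility is preserved by direct sums, quotients, and tensor products with arbitrary abelian groups.

**Lemma 1.** *If $\mathcal S$ is a sheaf on $X$ with admissible stalks, then $H^n(X;\mathcal S)=0$ for all $n\ge2$.*

*Proof.* Let $\mathbb F$ be a prime field. By $(*)$, $H^n_c(W;\mathbb F)=0$ for $n\ge2$ and every locally closed $W\subset X$. A sheaf of $\mathbb F$-vector spaces generated by one local section is the extension by zero of the constant sheaf on such a $W$. By induction, the assertion holds for sheaves of $\mathbb F$-vector spaces generated by finitely many local sections. Cohomology of a compactum commutes with directed colimits of sheaves, so it holds for all sheaves of $\mathbb F$-vector spaces.

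A sheaf annihilated by a positive integer has a finite filtration whose quotients are sheaves of vector spaces over prime fields. A sheaf with torsion stalks is a directed union of such sheaves. The general case now follows from the exact sequence
$$0\to\operatorname{Tors}\mathcal S\to\mathcal S\to\mathcal S\otimes\mathbb Q\to0.\qquad\square$$

Lemma 1 and the sequence $0\to\mathbb Z\to\mathbb Q\to\mathbb Q/\mathbb Z\to0$ give $\dim_{\mathbb Z}X\le2$. By the Edwards–Walsh theorem we may fix a cell-like map of compacta
$$f:Y\to X,\qquad \dim Y\le2.$$

A subset of $Y$ is *saturated* if it is a union of fibers. Let $Z'\subset Z$ be closed saturated subsets. Let $\mathcal A$ be a local system on $Z$ with admissible stalks that is pulled back from a polyhedron. Then
$$H^2(Z,Z';\mathcal A)=0. \tag{2.1}$$
Indeed, let $\mathcal A'$ be the extension by zero to $Y$ of $\mathcal A|(Z\setminus Z')$. The fibers of $f$ are cell-like, so $\mathcal A'$ is constant on each of them, and they are acyclic. By proper base change, $R^nf_*\mathcal A'=0$ for $n>0$, and $f_*\mathcal A'$ has admissible stalks. Hence the group in (2.1) is $H^2(X;f_*\mathcal A')=0$.

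**Lemma 2.** *Let $(R,R')$ be a pair of connected CW complexes with $\pi_1R'\to\pi_1R$ onto. Suppose $\Phi=\pi_2(R,R')$ is nilpotent and has admissible abelianization. If $Z'\subset Z$ are closed saturated subsets of $Y$, then every map $(Z,Z')\to(R,R')$ is homotopic rel $Z'$ to a map into $R'$.*

*Proof.* Put $\Phi_1=\Phi$ and $\Phi_{d+1}=[\Phi,\Phi_d]$. The group $\Phi_d/\Phi_{d+1}$ is a quotient of a tensor power of $\Phi_{\rm ab}$, so it is admissible. The kernel of $\pi_1R'\to\pi_1R$ acts on $\Phi$ by inner automorphisms, hence trivially on $\Phi_d/\Phi_{d+1}$. Thus $\Phi_d/\Phi_{d+1}$ defines a local system $\mathcal A_d$ on $R$.

Write $(Z,Z')$ as the inverse limit of compact polyhedral pairs $(Z_n,Z_n')$ of dimension at most two. Up to homotopy of pairs, the given map factors through some $u:(Z_n,Z_n')\to(R,R')$. We may assume that $u$ sends $Z_n'\cup Z_n^{(1)}$ into $R'$. Each remaining 2-cell then determines an element of $\Phi$, up to change of base point. Say that $u$ has *depth $d$* if all these elements lie in $\Phi_d$. Initially $u$ has depth 1.

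A map of depth $d$ determines a cocycle
$$o(u)\in C^2(Z_n,Z_n';u^*\mathcal A_d).$$
This construction is natural. The group $\pi_2(Z_n,Z_n'\cup Z_n^{(1)})$ is generated by translates of the 2-cells, so $u$ maps all of it into $\Phi_d$. By the relative Hurewicz theorem, the induced homomorphism to $\Phi_d/\Phi_{d+1}$ factors through the relative cellular 2-chains of the universal cover. Consequently, if $r$ is a cellular approximation to a bonding map, then $ur$ has depth $d$ and $o(ur)=r^*o(u)$.

By (2.1) and continuity of cohomology, we can therefore increase $n$ so that $o(u)$ is the coboundary of a relative 1-cochain $b$. For each edge outside $Z_n'$, choose an element of $\Phi_d$ representing the value of $b$. Homotope the image of the edge, rel endpoints, across a disc representing that element to a new path in $R'$. Extend the homotopy over the 2-cells. The element of each 2-cell is multiplied by translates of the chosen elements or their inverses. With the appropriate sign convention, this subtracts the coboundary of $b$ from $o(u)$. The new map has depth $d+1$.

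Since $\Phi$ is nilpotent, after finitely many steps every 2-cell represents the trivial element and can be compressed into $R'$. So the original map is homotopic, as a map of pairs, to a map into $R'$. Borsuk's homotopy extension theorem converts this into a homotopy rel $Z'$. $\square$

## 3. Replacing discs

Let $\{X_i\}_{i\in I}$ be a finite closed cover of $X$, and put $Y_i=f^{-1}(X_i)$. For any family indexed by $I$ and any nonempty $\alpha\subset I$, the subscript $\alpha$ denotes intersection. For example, $Y_\alpha=\bigcap_{i\in\alpha}Y_i$.

Suppose we are given the following data.

* A finite CW complex $K$ of dimension at most two, subcomplexes $K_i$, and a map $k:Y\to K$ with $k(Y_i)\subset K_i$.
* Finitely many disjoint closed 2-cells $D_v$ of $K$, each an embedded disc and a subcomplex, with base vertices $p_v\in\partial D_v$. Each $K_i$ either contains $D_v$ or misses it.
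* Connected 2-complexes $E_v$ containing $\partial D_v$ as a subcomplex, with $\pi_1E_v$ abelian and admissible.

Let $K'$ and $K_i'$ be obtained from $K$ and $K_i$ by replacing each $D_v$ with $E_v$. If $D_v\subset K_\alpha$, a *relator of type $(v,\alpha)$* is a commutator
$$[a,\gamma b\gamma^{-1}],$$
where $a,b$ are edge loops in $E_v$ and $\gamma$ is an edge loop in $K'_\alpha$, all based at $p_v$. It will be essential that $a$ and $b$ lie in the same $E_v$.

Given a set of relators with specified types, form $L$ by attaching a 2-cell to $K'$ along each of them. Let $L_i$ consist of $K_i'$ and the cells whose types $(v,\alpha)$ have $i\in\alpha$.

**Lemma 3.** *For some finite set of relators there is a map $k':Y\to L$ with $k'(Y_i)\subset L_i$ for all $i$.*

*Proof.* Since $Y$ is compact, it suffices to find $k'$ when all relators are used. Form $\widehat L$ from $L$ by attaching a cone on each $E_v$. Let $\widehat L_i$ consist of $L_i$ and the cones on those $E_v$ that lie in $L_i$. Identifying $D_v$ with the cone on $\partial D_v$, we have $K\subset\widehat L$ and $k(Y_i)\subset\widehat L_i$.

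We check that Lemma 2 applies to each component $(R,R')$ of $(\widehat L_\alpha,L_\alpha)$. By van Kampen's theorem, $\pi_1R'\to\pi_1R$ is onto. Its kernel $J$ is the product of the normal closures of the images of $\pi_1E_v$, for $E_v\subset R'$. The relators of type $(v,\alpha)$ make each of these normal closures abelian. There are finitely many of them, so $J$ is nilpotent by Fitting's theorem. The group $\Phi=\pi_2(R,R')$ is a central extension of $J$, hence is also nilpotent.

Up to homotopy rel $E_v$, the cone on $E_v$ is obtained by attaching cells of dimension at least two. Therefore $\Phi$ is generated by translates of the images of the groups
$$\pi_2(\operatorname{Cone}E_v,E_v)\cong\pi_1E_v.$$
So $\Phi_{\rm ab}$ is a quotient of a direct sum of admissible groups, and is admissible. Lemma 2 can be applied component by component, since the fibers of $f$ are connected.

List the nonempty subsets of $I$ in order of nonincreasing cardinality. We deform $k$ into $L$ on the sets $Y_\alpha$ in this order, keeping $k(Y_\beta)\subset\widehat L_\beta$ for all $\beta$. Let $Y^*$ be the union of the sets preceding $Y_\alpha$, and suppose $k(Y^*)\subset L$. Lemma 2 deforms $k|Y_\alpha$ within $\widehat L_\alpha$ into $L_\alpha$, rel $Y_\alpha\cap Y^*$.

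Extend this homotopy to be stationary on $Y^*$. Then extend it successively over each later $Y_\beta$, with values in $\widehat L_\beta$, by the homotopy extension theorem. This is possible because $Y_\beta$ meets the earlier sets in a union of sets $Y_{\beta'}$ with $\beta'\supsetneq\beta$. On these the homotopy already takes values in $\widehat L_{\beta'}\subset\widehat L_\beta$.

The final map sends $Y_i$ into $L\cap\widehat L_i=L_i$. $\square$

## 4. Finger moves

Let $M\subset\mathbb R^4$ be open and connected. A *2-polyhedron in $M$* means a closed, locally finite subpolyhedron of $M$ of dimension at most two. The first lemma is Casson's observation [C]; see also [FQ, §1.5].

**Lemma 4.** *Let $P,S$ be disjoint 2-polyhedra in $M$, and put $J=\ker(\pi_1(M\setminus P)\to\pi_1M)$. Suppose finitely many loops in $S$ represent conjugacy classes in $[J,J]$. Then there is a PL map $\theta:P\to M\setminus S$ such that these loops are null-homotopic in $M\setminus\theta(P)$. The map $\theta$ equals the inclusion outside a compact set and is homotopic to the inclusion in $M$.*

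*Proof.* By general position, $J$ is generated by meridians of 2-simplices of $P$, joined to the base point by arbitrary paths. So the given loops lie in the normal closure of finitely many commutators $[\mu,\mu']$ of meridians. For each of these, the two joining paths form a path from $P$ to $P$. Perturb these paths to disjoint embedded arcs that miss $S$ and meet $P$ only at their endpoints.

Choose disjoint thin regular neighborhoods $W_1,\dots,W_r$ of the arcs, missing $S$. Each $W_l$ is a 4-ball meeting $P$ in two standard disjoint discs. Arcs have codimension three, so the inclusion
$$M\setminus\Big(P\cup\bigcup_l\operatorname{int}W_l\Big)\longrightarrow M\setminus P$$
is an isomorphism on $\pi_1$. In the smaller space, the given loops therefore lie in the normal closure of the images of the commutator subgroups of the groups $\pi_1(\partial W_l\setminus P)$. Each of these groups is generated by two meridians.

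Inside $W_l$, push a finger of one disc along the arc through the other disc. The linking torus at a resulting double point shows that the two meridians commute in the new complement. These finger moves define $\theta$. $\square$

**Lemma 5.** *Let $P_1,P_2$ be disjoint 2-polyhedra in $M$. In each $P_l$, let finitely many loops be given, each a commutator of two loops in $P_l$ that are null-homotopic in $M$. Then there are disjoint 2-polyhedra $P_1^*,P_2^*$ in $M$ and maps $\theta_l:P_l\to P_l^*$ that send the given loops to null-homotopic loops. Outside a compact subset of $M$, we have $P_l^*=P_l$ and $\theta_l$ is the identity.*

*Proof.* Apply Lemma 4 with $(P,S)=(P_2,P_1)$ to obtain $\theta_2$. Let $P_1'$ be the union of $P_1$ and the images of PL null-homotopies of its given loops in $M\setminus\theta_2(P_2)$.

The $\theta_2$-images of the given loops of $P_2$ are still commutators of loops null-homotopic in $M$. So Lemma 4 applies with $(P,S)=(P_1',\theta_2(P_2))$ and gives a map $\theta$. Put $P_1^*=\theta(P_1')$ and $\theta_1=\theta|P_1$. Let $P_2^*$ be the union of $\theta_2(P_2)$ and the images of PL null-homotopies of its loops in $M\setminus P_1^*$. $\square$

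**Lemma 6.** *Let $O\subset\mathbb R^4$ be a closed cube. Let $\Delta_1,\Delta_2$ be its intersections with two planes that meet only at its center. Let $N\ge1$. Suppose $E_1\supset\partial\Delta_1$ is a compact 2-dimensional polyhedron with $H^2(E_1,\partial\Delta_1;\mathbb Z)\cong\mathbb Z/N$. Let $E_2$ be obtained by attaching a 2-cell to $\partial\Delta_2$ by an $N$-fold covering.*

*Then the inclusions of the circles $\partial\Delta_l$ extend to PL maps $E_l\to O$ that have disjoint images and send $E_l\setminus\partial\Delta_l$ into $\operatorname{int}O$.*

*Proof.* Map $E_1$ into $O$ in general position rel $\partial\Delta_1$, with the remaining points going into $M=\operatorname{int}O$. Let $P$ be the part of the image in $M$. Only finitely many points are identified, and this does not change second cohomology. By duality,
$$H_1(M\setminus P)\cong H_c^2(P)\cong\mathbb Z/N.$$

Take a closed collar of $\partial\Delta_2$ in $\Delta_2$ that misses $P$, and let $S$ be its part in $M$. The $N$-th power of its inner boundary is null-homologous in $M\setminus P$. Since $M$ is simply connected, Lemma 4 applies. It modifies the map of $E_1$, away from the collar, so that this power bounds a PL singular disc in the complement of the image. That disc and the collar, covered $N$ times, define the map of $E_2$. $\square$

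## 5. The inductive step

Fix an embedding $X\subset\ell^2$, and let $B(x,r)$ denote an open ball in $\ell^2$. An *$\varepsilon$-stage* is a triple $(U,c,g)$ consisting of an open set $U\subset\mathbb R^4$ and maps
$$c:U\to\ell^2,\qquad g:Y\to U,\qquad\text{with }\ \|cg-f\|<\varepsilon.$$
We write $U(x,r)=c^{-1}(B(x,r))$, and similarly for other stages.

**Proposition 7.** *For every $\varepsilon$-stage $(U,c,g)$ there is $\eta\in(0,\varepsilon)$ with the following property. For every $\delta\in(0,\eta/7)$ there is a $16\delta$-stage $(U',c',g')$ such that:*

**(a)** *$\overline{U'}$ is a compact subset of $U$, and it maps into a compact polyhedron of dimension at most two in $\mathbb R^4$ by a map moving points less than $\delta$;*

**(b)** *$\|c'-c\|<6\varepsilon$ and $\operatorname{dist}(c'(\cdot),X)<\delta$ on $U'$;*

**(c)** *for every $x\in X$, the set $U'(x,\eta)$ is contained in $U(x,7\varepsilon)$ and is contractible in it.*

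The proof occupies the rest of this section.

### Step 1. A 2-complex with double points

Embed $Y$ in another copy of $\ell^2$. Extend $f$ and $g$ to maps $\bar f:\ell^2\to\ell^2$ and $\bar g:\ell^2\to\mathbb R^4$. The set
$$\Omega=\{y:\bar g(y)\in U,\ \|c\bar g(y)-\bar f(y)\|<\varepsilon\}$$
is an open neighborhood of $Y$. Each fiber $f^{-1}(x)$ is cell-like, so it has an open neighborhood $\Omega_x$ that is contractible in $\Omega\cap\bar f^{-1}B(x,\varepsilon)$. Thus $\bar g|\Omega_x$ is null-homotopic in $U(x,2\varepsilon)$.

There is $\eta\in(0,\varepsilon)$ such that, for every $x\in X$, the set
$$\{y:\operatorname{dist}(y,Y)<\eta,\ \|\bar f(y)-x\|<\eta\}$$
lies in some $\Omega_{x'}$ with $\|x-x'\|<\varepsilon$. Otherwise, take counterexamples $x_n\to x'$ with $\eta_n\to0$. They yield points outside $\Omega_{x'}$ accumulating at $f^{-1}(x')$, which is impossible. Fix this $\eta$, and let $0<\delta<\eta/7$.

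The nerve of a fine cover of $Y$ gives a finite simplicial complex $K$ of dimension at most two and maps $k:Y\to K$ and $\lambda:K\to\Omega$. We can make $\lambda k$ arbitrarily close to the inclusion and put $\lambda(K)$ in an arbitrarily small neighborhood of $Y$. Choose them so that $\lambda(K)$ lies in the open $\eta$-neighborhood of $Y$ and $\varphi=\bar f\lambda$ satisfies
$$\|\varphi k-f\|<\delta,\qquad \operatorname{dist}(\varphi(\cdot),X)<\delta. \tag{5.1}$$

Subdivide $K$ finely, so that in particular the $\varphi$-image of each simplex has diameter less than $\delta$. Let $j:K\to U$ be a simplexwise linear approximation to $\bar g\lambda$ with generic vertex images. If the approximation is close enough, the linear homotopy $j_t$ from $j$ to $\bar g\lambda$ lies in $U$ and satisfies $\|cj_t-\varphi\|<\varepsilon$. Hence
$$\|cj-\varphi\|<\varepsilon, \tag{5.2}$$
and, by the choice of $\eta$,
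$$j|\varphi^{-1}B(x,\eta)\ \text{ is null-homotopic in }U(x,3\varepsilon)\quad\text{for every }x\in X. \tag{5.3}$$

The only singularities of $j$ are finitely many transverse double points between interiors of 2-simplices. Let $V\subset K$ be the set of their preimages. For $v\in V$, let $\bar v$ be the other point with the same image.

Around each double point $z=j(v)=j(\bar v)$ choose closed cubes $O_z\subset\operatorname{int}O_z^+$, centered at $z$, with the $O_z^+$ disjoint and contained in $U$. Choose them so small that
$$j^{-1}(O_z)=D_v\sqcup D_{\bar v},\qquad j^{-1}(O_z^+)=D_v^+\sqcup D_{\bar v}^+,$$
where $D_v\subset D_v^+$ are discs about $v$ in the interior of a 2-simplex. By (5.2), we may also require
$$\|c(y)-\varphi(\kappa)\|<\varepsilon\qquad\text{for }y\in O_z^+,\ \kappa\in D_v^+\cup D_{\bar v}^+. \tag{5.4}$$

Finally, cover $X$ by finitely many nonempty closed sets $X_i$ of diameter less than $\delta$, and choose $x_i\in X_i$. Let $K_i$ be the union of the closed simplices meeting $k(Y_i)$, where $Y_i=f^{-1}(X_i)$. Then
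$$\varphi(K_i)\subset B(x_i,3\delta). \tag{5.5}$$

### Step 2. Removing the double points

Refine the cell structure of $K$ so that each $D_v$ is a single closed 2-cell. We apply Lemma 3 twice.

First choose one member $v$ of each pair $\{v,\bar v\}$. Replace $D_v$ by a triangulated infinite mapping telescope of circle maps of degrees $2,3,4,\dots$, starting at $\partial D_v$. Its fundamental group is $\mathbb Q$. The map and the finitely many relators supplied by Lemma 3 involve only compact parts of the telescopes. We may therefore truncate all the telescopes at the same finite level. Call the truncations $E_v$. There is $N\geq1$ such that each $E_v$ is homotopy equivalent to a circle and $\partial D_v$ represents $N$ times a generator. In particular, $H^2(E_v,\partial D_v)\cong\mathbb Z/N$.

Now apply Lemma 3 to the resulting finite complex, including its relator cells. This time replace each $D_{\bar v}$ by the complex $E_{\bar v}=\partial D_{\bar v}\cup_N e^2$, whose fundamental group is $\mathbb Z/N$. Neither this replacement nor the attachment of relator cells changes the 1-skeleton.

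The outcome is as follows. Let $K'$ be $K$ with all the discs $D_v$, $v\in V$, replaced by the $E_v$. There are a complex $L$, obtained from $K'$ by attaching cells along finitely many relators, and a map
$$k':Y\to L,\qquad k'(Y_i)\subset L_i. \tag{5.6}$$

Define a PL map $h:K'\to U$ by using $j$ outside the $E_v$ and Lemma 6 in each cube $O_z$. The sets $h(E_v)$ are pairwise disjoint. Put $Q_0=h(K')$. Define $\rho:Q_0\to K$ to be $j^{-1}$ outside the interiors of the cubes $O_z$. On $h(E_v)$, let $\rho$ be any extension with values in the disc $D_v$. Then
$$\rho h(K_i')\subset K_i. \tag{5.7}$$

It remains to realize the relator cells in $U$ while keeping a map back to $K$.

### Step 3. Tethers

An *$r$-tether* on a set $S\subset U$ is a map $\sigma:S\to K$ together with a homotopy $H_t:S\to U$ from the inclusion to $j\sigma$, such that
$$\|cH_t-\varphi\sigma\|<r\quad\text{for all }t.$$
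Tethers on finitely many closed sets glue if they agree on the intersections.

An $r$-tether on a compact set extends to an $r$-tether on a neighborhood. To see this, extend $\sigma$ to a compact neighborhood, using that $K$ is an ANR. Extend $H$ into $\mathbb R^4$ with the prescribed ends, by Tietze's theorem. Then shrink the neighborhood so that the values lie in $U$ and the inequality holds.

By (5.2) and (5.4), the map $\rho$ with the linear homotopy is an $\varepsilon$-tether on $Q_0$. Extend $\rho$ to an open neighborhood $T\subset U$ of $Q_0$. Take $T$ so small that the linear homotopy still gives an $\varepsilon$-tether and
$$\rho(T\cap O_z)\subset D_v^+\cup D_{\bar v}^+\qquad(z=j(v)). \tag{5.8}$$
Call this the *original tether*, and put $\psi=\varphi\rho:T\to\ell^2$. Following the tether and then using (5.3), we see that
$$\psi^{-1}B(x,\eta)\ \text{ is contractible in }U(x,3\varepsilon)\quad\text{for every }x\in X. \tag{5.9}$$

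### Step 4. Moving the relators into disjoint sets

For $z=j(v)$, let $\Sigma_z\subset O_z$ be the union of the segments from $z$ to the points of $h(E_v^{(1)}\cup E_{\bar v}^{(1)})$. It is a contractible compact polyhedron of dimension at most two.

Consider one of the relators $w=[a,\gamma b\gamma^{-1}]$ of $L$, of type $(v,\alpha)$. By (5.5) and (5.7), the loops $ha$, $hb$ and $h\gamma$ lie in the open set
$$T_\alpha=\bigcap_{i\in\alpha}\psi^{-1}B(x_i,3\delta).$$
Approximate $h\gamma$ by a polygonal loop $\tau_w$ with the same base point $h(p_v)$ and with all other vertices generic. Choose a based PL homotopy from $h\gamma$ to $\tau_w$ in $T_\alpha$.

Let $Q_1\subset T$ be the union of $Q_0$ and the images of all these homotopies. It is a compact polyhedron of dimension at most two. The loop $hw$ is homotopic in $Q_1\cap T_\alpha$ to
$$w'=[ha,\ \tau_w(hb)\tau_w^{-1}]. \tag{5.10}$$

Let $G_v$ be the union of $h(p_v)$ and the loops $\tau_w$ for all relators whose type has first entry $v$. It is a finite connected graph. By general position in $\mathbb R^4$, the graphs $G_v$ are pairwise disjoint, and $G_v$ meets $\bigcup_z\Sigma_z$ only at $h(p_v)$. For a relator of type $(v,\alpha)$ we have $v\in K_\alpha$, so (5.5) gives
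$$\psi(G_v)\subset B(\varphi(v),6\delta). \tag{5.11}$$

The continua
$$S_z=\Sigma_z\cup G_v\cup G_{\bar v}\qquad(z=j(v))$$
are pairwise disjoint. By (5.8), $Q_1\cap S_z$ is the disjoint union of the compact sets $A_v$ and $A_{\bar v}$, where
$$A_v=G_v\cup\big(Q_1\cap\Sigma_z\cap\rho^{-1}(D_v^+)\big).$$
Each loop (5.10) belonging to $v$ is a commutator of two loops in $A_v$ that are null-homotopic in $S_z$.

### Step 5. Two tethers on each $S_z$

**Claim.** *Let $v\in V$ and $z=j(v)$. The original tether on $A_v$ extends to a $6\varepsilon$-tether on all of $S_z$, whose map $\rho_v$ satisfies $\varphi\rho_v(S_z)\subset B(\varphi(v),6\delta)$.*

*Proof.* Keep the original tether on $G_v$. Extend $\rho|(A_v\cap\Sigma_z)$ to a map $\rho_v:\Sigma_z\to D_v^+$, and use the linear homotopy on $\Sigma_z$. This is an $\varepsilon$-tether by (5.4).

The remaining graph $G=G_{\bar v}$ meets $\Sigma_z\cup G_v$ in the single point $p=h(p_{\bar v})$. Put $\kappa=\rho_v(p)\in D_v^+$, and define $\rho_v\equiv\kappa$ on $G$. By (5.1), there is $x\in X$ with $\|x-\varphi(\bar v)\|<\delta$. By (5.11),
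$$\psi(G)\subset B(x,7\delta)\subset B(x,\eta).$$
Hence $G$ is contractible in $U(x,3\varepsilon)$, by (5.9). Also $\|\varphi(\kappa)-\varphi(\bar v)\|<2\varepsilon$, by (5.4). Therefore $G$ is contractible in $W=U(\varphi(\kappa),6\varepsilon)$.

The homotopy we need is already prescribed on the connected graph
$$(G\times\{0,1\})\cup(\{p\}\times[0,1]).$$
It is the inclusion on $G\times\{0\}$, constant on $G\times\{1\}$, and a path in $W$ on the joining interval. This map into $W$ is null-homotopic, so it extends over $G\times[0,1]$. This completes the tether. The bound on $\varphi\rho_v$ follows from (5.11) and $\operatorname{diam}\varphi(D_v^+)<\delta$. $\square$

Choose disjoint compact neighborhoods $\widehat A_v,\widehat A_{\bar v}$ of $A_v,A_{\bar v}$ in $Q_1$. Then $\widehat A_v\cap S_z=A_v$. So the tether of the Claim glues to the original tether on $\widehat A_v$. Extend the result to a neighborhood of $S_z\cup\widehat A_v$. Call it the *$v$-tether*, and still denote its map by $\rho_v$.

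Now choose connected open neighborhoods $M_z$ of $S_z$ with pairwise disjoint compact closures in $U$. Take them so small that, for both points $v\in j^{-1}(z)$, the $v$-tether is defined on $\overline M_z$ and
$$Q_1\cap\overline M_z\subset\widehat A_v\cup\widehat A_{\bar v},\qquad \varphi\rho_v(\overline M_z)\subset B(\varphi(v),6\delta). \tag{5.12}$$

Put $P_v=\widehat A_v\cap M_z$. Then $Q_1\cap M_z=P_v\sqcup P_{\bar v}$. Both parts are open and closed in this intersection, so they are 2-polyhedra in $M_z$. Each has its own tether, defined on all of $M_z$. We are therefore free to modify them within a compact part of $M_z$, provided they stay disjoint.

### Step 6. The new stage

Apply Lemma 5 in each $M_z$ to $P_v,P_{\bar v}$ and their loops (5.10). Put
$$Q=\Big(Q_1\setminus\bigcup_zM_z\Big)\cup\bigcup_{v\in V}P_v^*.$$
This is a compact polyhedron of dimension at most two. The maps of Lemma 5 extend by the identity to a map $\theta:Q_1\to Q$.

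Use the original tether on $Q_1\setminus\bigcup M_z$ and the $v$-tether on $\overline{P_v^*}$. We have
$$\overline{P_v^*}\subset P_v^*\cup(\widehat A_v\cap\partial M_z).$$
So these closures are pairwise disjoint, and the tethers agree on all overlaps. We obtain a $6\varepsilon$-tether on $Q$. Extend it to an open neighborhood $U'$ of $Q$ small enough for (a) to hold. Let $\rho':U'\to K$ be its map, and define
$$c'=\varphi\rho'.$$

The tether inequality at time zero and (5.1) give (b).

For $x\in X$, the tether deforms the inclusion of $U'(x,\eta)$ to $j\rho'$ inside $U(x,6\varepsilon+\eta)\subset U(x,7\varepsilon)$. Moreover, $\rho'$ sends $U'(x,\eta)$ into $\varphi^{-1}B(x,\eta)$. So (5.3) gives (c).

It remains to define $g'$. By (5.12), both $c'\theta$ and $\psi$ send $P_v$ into $B(\varphi(v),6\delta)$. Elsewhere on $Q_1$ they agree. Thus
$$\|c'\theta-\psi\|<12\delta\quad\text{on }Q_1. \tag{5.13}$$

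Extend $\theta h:K'\to Q$ to a map $h':L\to Q$ as follows. On the cell attached along a relator $w$ of type $(v,\alpha)$, first use the $\theta$-image of the homotopy from $hw$ to $w'$ in $Q_1\cap T_\alpha$. Then use a null-homotopy of $\theta w'$ in $P_v^*$.

For $i\in\alpha$, the first part has $c'$-image in $B(x_i,15\delta)$, by (5.13). The second has $c'$-image in $B(x_i,9\delta)$, by (5.5) and (5.12). Also $c'\theta h(K_i')\subset B(x_i,15\delta)$ for every $i$, by (5.5), (5.7) and (5.13). Hence
$$c'h'(L_i)\subset B(x_i,15\delta)\quad\text{for every }i.$$

Put $g'=h'k'$. By (5.6) and $\operatorname{diam}X_i<\delta$, we get $\|c'g'-f\|<16\delta$. This proves Proposition 7. $\square$

## 6. Proofs of the main results

**Proof of Theorem B.** Put $\varepsilon_0=\varepsilon/7$. Choose an embedding $e:X\to\ell^2$ with $\|e\|<\varepsilon_0$. Identify $X$ with its image under $(s,e)$ in the Hilbert space $\mathbb R^4\oplus\ell^2\cong\ell^2$. Then
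$$U_0=\mathbb R^4,\qquad c_0(y)=(y,0),\qquad g_0=sf$$
is an $\varepsilon_0$-stage.

Given an $\varepsilon_n$-stage $(U_n,c_n,g_n)$, take $\eta_n<\varepsilon_n$ from Proposition 7. Choose $\delta_n>0$ so that
$$\varepsilon_{n+1}:=16\delta_n<\eta_n/8,$$
and let $(U_{n+1},c_{n+1},g_{n+1})$ be the resulting stage.

By (a), the set $C=\bigcap_nU_n$ is compact. It admits maps with arbitrarily small fibers to polyhedra of dimension at most two, so $\dim C\le2$. By (b), the maps $c_n|C$ converge uniformly to a map $q:C\to X$, and
$$\|q-c_n\|\le6\sum_{m\ge n}\varepsilon_m<7\varepsilon_n\quad\text{on }C. \tag{6.1}$$
For $n=0$ this gives $|sq(y)-y|<\varepsilon$.

Fix $x\in X$, and put $F_n=U_n(x,7\varepsilon_n)$. This open set is nonempty, because it contains $g_n(f^{-1}(x))$. By (6.1) and $\varepsilon_n\to0$,
$$q^{-1}(x)=\bigcap_nF_n.$$
The closure of $F_{n+1}$ is a compact subset of $U_n$. By (b), on this closure
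$$\|c_n-x\|\le6\varepsilon_n+7\varepsilon_{n+1}<7\varepsilon_n.$$
Thus $\overline{F_{n+1}}\subset F_n$. It follows that $q^{-1}(x)$ is nonempty and that the $F_n$ form a neighborhood basis for it in $\mathbb R^4$.

Since $7\varepsilon_{n+1}<\eta_n$, property (c) shows that $F_{n+1}$ is contractible in $F_n$. Any map from $q^{-1}(x)$ to an ANR extends over some $F_n$, and is therefore null-homotopic. So $q$ is cell-like. $\square$

**Proof of Theorem A.** Let $X$ be the compactum in (DW). For every prime field $\mathbb F$, the standard product formula over a field and the inequality $\dim_{\mathbb F}\le\dim_{\mathbb Z}$ (see [D3]) give
$$2\dim_{\mathbb F}X=\dim_{\mathbb F}(X\times X)\le\dim_{\mathbb Z}(X\times X)=3.$$
Hence $X$ satisfies $(*)$. Theorem B, with $s$ constant, gives a cell-like map $q:C\to X$ with $\dim C\le 2$ and $C$ inside the prescribed coordinate ball of the 4-manifold $M$.

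Decompose $M$ into the fibers of $q$ and the points of $M\setminus C$. This is an upper semicontinuous decomposition into compact sets. So the quotient $M\cup_qX$ is metrizable, and the quotient map is proper and cell-like. The quotient contains $X$ as a closed subset, and is therefore infinite-dimensional. $\square$

**Proof of Corollary C.** Take the same $X$ and $q:C\to X$, with $C$ inside the 4-ball $D^4$. Since $\dim X>m$, there are a closed set $A\subset X$ and a map $u:A\to S^m$ that does not extend over $X$. By the homotopy extension theorem, $u$ is essential.

The map $uq:q^{-1}(A)\to S^m$ is null-homotopic, since $\dim q^{-1}(A)\le2<m$. It therefore extends over $D^4$. The extension descends to the cell-like quotient of $D^4$ obtained by collapsing the fibers $q^{-1}(x)$, $x\in A$. The induced map restricts to $u$ on $A$, so it is essential. $\square$
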